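\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}

\newtheorem*{remarks}{Remarks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Energy cascades for the rBO equation]{Exponential energy cascades and optimal growth of Sobolev norms for the regularized Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the maximal order of growth of Sobolev norms for the regularized Benjamin-Ono equation, on the line and on the circle: it is exponential. At every energy larger than $4\pi$ there are smooth solutions which send almost all of their energy to exponentially high frequencies, at an explicit speed. Smooth data with exponential growth are dense in $L^2$. On the line, generic data in $H^s$, $1/2<s<1$, have unbounded orbits. The cascades are obtained from an ordinary differential equation for the leading eigenfunction of a Hankel operator, whose error terms are controlled by the conserved energy alone.
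\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the long time behavior of real solutions of the initial value problem for the regularized Benjamin-Ono (rBO) equation
\begin{equation}\label{rBO}
\begin{cases}
\partial_t u+\partial_x u+\mathcal H\partial^2_{xt}u+u\partial_x u=0,\qquad t\in\R,\ x\in\X,\\
u(0,x)=\varphi(x),
\end{cases}
\end{equation}
where $\X$ is $\R$ or $\T=\R/2\pi\mathbb Z$ and $\mathcal H$ is the Hilbert transform. We put $\widehat f(\xi)=\int_\X f(x)e^{-ix\xi}dx$, and we let $\mu$ be $1/2\pi$ times Lebesgue measure if $\X=\R$, and $1/2\pi$ times counting measure if $\X=\T$. The operator $D=\mathcal H\partial_x$ has symbol $|\xi|$, and
\[
\|f\|_s^2=\int(1+|\xi|)^{2s}|\widehat f|^2d\mu,\qquad
\mathcal E(f;J)=\int_{|\xi|\in J}|\xi|\,|\widehat f|^2d\mu .
\]
The energy and the Hamiltonian,
\[
E(u)=\|u\|_{1/2}^2=\int_\X(u^2+uDu)\,dx,\qquad P(u)=\int_\X\Big(\frac{u^2}2+\frac{u^3}6\Big)dx,
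\]
are conserved.

The rBO equation, also called the Benjamin-Ono-BBM equation, is an alternative to the Benjamin-Ono (BO) equation as a model for long internal waves, see \cite{BoKa}. It is globally well-posed in $H^s(\X)$ for $s>1/2$, see \cite{An} and \cite{FRS}. Fonseca, Rodr\'iguez-Blanco and Sandoval \cite{FRS} showed that the flow also preserves $H^s(\R)\cap L^2(|x|^{2r}dx)$ for $r<5/2$, and that this range of weights is sharp. Their global theory rests on the Brezis-Gallou\"et inequality and gives the a priori bound $\|u(t)\|_s\le \exp(Ce^{C|t|})$. For the BO equation the higher conservation laws keep every smooth solution bounded in every $H^s$. For the rBO equation no such laws are known, and the computations in \cite{BoKa} indicate that it is not integrable. To our knowledge it was not known whether any solution of \eqref{rBO} is unbounded in some $H^s$.

This is an instance of Bourgain's problem on unbounded Sobolev orbits of Hamiltonian equations \cite{Bo}. Such orbits are known for the cubic Schr\"odinger equation on $\R\times\T^d$, $2\le d\le4$ \cite{HPTV}, for the cubic Szeg\H o equation \cite{Po1}, \cite{GG3}, and, with exponential growth, for two integrable relatives of the latter \cite{Xu}, \cite{Th}. Very recently Chen obtained them for the cubic half-wave equation, on the line \cite{Ch1} and on the circle \cite{Ch2}. The solutions in \cite{Ch2} grow exponentially. They are constructed backwards from $t=\infty$ around explicit profiles, and in general they do not belong to $H^{3/2}$.

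Our goal is to find the true order of growth for \eqref{rBO}. For $\beta,\lambda>0$ and $\theta\in\R$, let $U_{\beta,\lambda,\theta}$ be the real smooth function (of mean zero if $\X=\T$) with
\[
\widehat U_{\beta,\lambda,\theta}(\xi)=\beta a_\lambda e^{i\theta}e^{-\lambda\xi}\quad(\xi>0),\qquad
a_\lambda=\begin{cases}4\pi\lambda,&\X=\R,\\ 4\pi\sinh\lambda,&\X=\T.\end{cases}
\]
On the line,
\[
U_{\beta,\lambda,\theta}(x)=4\beta\,\frac{\cos\theta-(x/\lambda)\sin\theta}{1+(x/\lambda)^2}.
\]
In both cases
\begin{equation}\label{Unorm}
\mathcal E(U_{\beta,\lambda,\theta};[0,\infty))=4\pi\beta^2,\qquad \|U_{\beta,\lambda,\theta}\|_0^2\le 8\pi\beta^2\lambda .
\end{equation}
Our results are the following.

\begin{theorem}\label{Main1}
Let $\X=\R$ or $\T$, $\beta_0>1$ and $0<\eps<1$. There is $c=c(\beta_0,\eps)>0$ with the following property. Let $\beta\ge\beta_0$, $0<\lambda\le c$, $s>1/2$, and let $\theta\mapsto b_\theta\in H^s(\X)$ be continuous and $2\pi$-periodic, with $\|b_\theta\|_{1/2}\le c\beta$. Then for some $\theta$ the solution of \eqref{rBO} with $\varphi=U_{\beta,\lambda,\theta}+b_\theta$ satisfies
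\begin{equation}\label{cascade}
\mathcal E\big(u(t);[e^{(1-\eps)\kappa t},e^{(1+\eps)\kappa t}]\big)\ge(1-\eps)\,4\pi\beta^2,\qquad \kappa=\sqrt{\beta^2-1},
\end{equation}
for all large $t$.
\end{theorem}

\begin{theorem}\label{Main2}
Let $\X=\R$ or $\T$.
\begin{enumerate}
\item[(i)] For $s>1/2$, every solution in $H^s(\X)$ satisfies
\[
\|u(t)\|_s\le\|\varphi\|_s\exp\big(C_s\sqrt{E(\varphi)}\,|t|\big),\qquad t\in\R .
\]
\item[(ii)] Let $E_0>4\pi$ and $0<k<\sqrt{E_0/4\pi-1}$. There are $\varphi\in C_c^\infty(\X)$ with $E(\varphi)=E_0$ (of mean zero if $\X=\T$) and $t_0>0$ such that
\begin{equation}\label{growth}
\|u(t)\|_s\ge e^{(s-1/2)kt}\qquad\text{for all } s>1/2,\ t\ge t_0 .
\end{equation}
\item[(iii)] For every $k>0$ and $0\le r<1/2$, the data in $\bigcap_sH^s(\X)$ whose solutions satisfy \eqref{growth} for some $t_0$ are dense in $H^r(\X)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Main3}
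Let $1/2<s<1$. For all $\varphi$ in a dense $G_\delta$ subset of $H^s(\R)$,
\[
\limsup_{t\to+\infty}\|u(t)\|_s=\limsup_{t\to-\infty}\|u(t)\|_s=\infty .
\]
\end{theorem}

\begin{remarks}\hskip10pt
\begin{enumerate}
\item[a)] By Theorem \ref{Main2}, the supremum of the exponential growth rates of $\|u(t)\|_s$ at energy $E_0>4\pi$ lies between $(s-\frac12)\sqrt{E_0/4\pi-1}$ and $C_s\sqrt{E_0}$. Part (i) is a standard commutator estimate, and the point is that it is optimal. In particular no conservation law controls an $H^s$ norm with $s>1/2$, even on the weighted spaces of \cite{FRS}.
\item[b)] On the line, the solitary wave of speed $-v<0$ has the profile $U_{1+v,\,v/(1+v),\,\pi}$, and $4\pi$ is the infimum of the energies of these waves. We do not prove that exponential growth is impossible below this energy. Theorem \ref{Main3} shows that unbounded orbits exist at arbitrarily small energy.
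\item[c)] Only one real parameter is adjusted in Theorem \ref{Main1}. The perturbation $b_\theta$ may be as smooth as one likes, and it may be large if $\beta$ is large.
\item[d)] At high frequencies \eqref{rBO} is close to a quadratic Szeg\H o equation of the kind studied by Thirouin \cite{Th}. The Lax structure by Hankel operators comes from G\'erard and Grellier \cite{GG1} and from \cite{Th}, and the exponential concentration of a rational profile appears in \cite{Xu} and \cite{Th}. The new ingredient is Proposition \ref{ode}, an equation for one complex number $Z(u)$ which holds for the full rBO flow with an error that is small relative to $|Z|$. Thanks to it we never linearize around a profile, and we need no information on the radiation other than its energy.
\item[e)] Theorem \ref{Main3} uses Pocovnicu's turbulent Szeg\H o solution \cite{Po1}, an approximation in the spirit of \cite{GG2} and \cite{Po2}, and the Baire category scheme of Hani \cite{Ha}, in the form with spatial translations used by Chen \cite{Ch1}.
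\end{enumerate}
\end{remarks}

\section{Preliminary results}

We write the equation as
\begin{equation}\label{eq}
\partial_tu=-\partial_xR,\qquad R=(1+D)^{-1}F,\qquad F=u+\tfrac12u^2 .
\end{equation}
For $s>1/2$ this is an ordinary differential equation in $H^s$, with a vector field that is Lipschitz on bounded sets. Thus solutions belong to $C^1(\R;H^s)$ and depend continuously on the data.

\subsection{Hankel operators}

Let
\[
G=[0,\infty),\ o=0\quad\text{if }\X=\R,\qquad G=\{\tfrac12,\tfrac32,\dots\},\ o=\tfrac12\quad\text{if }\X=\T .
\]
We equip $G$ with the measure $\mu$ (Lebesgue or counting measure, divided by $2\pi$). The norm of $L^2(G,\mu)$ is $\|\cdot\|$, and $\la f,g\ra=\int_G f\bar g\,d\mu$. For real $u\in H^{1/2}$ and $\xi\in G$ put
\[
\Gamma_uf(\xi)=\int_G\widehat u(\xi+\eta)\ov{f(\eta)}\,d\mu(\eta),\qquad
T_uf(\xi)=\int_G\widehat u(\xi-\eta)f(\eta)\,d\mu(\eta).
\]
The operator $\Gamma=\Gamma_u$ is antilinear and $\la\Gamma f,g\ra=\la\Gamma g,f\ra$. So it is symmetric for the real scalar product $\re\la\cdot,\cdot\ra$, and $\Gamma^2$ is complex linear and nonnegative. If $\sigma_1^2\ge\sigma_2^2\ge\cdots$ are the eigenvalues of $\Gamma^2$, the Hilbert-Schmidt norm of the kernel gives
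\begin{equation}\label{HS}
4\pi\sum_j\sigma_j^2=\mathcal E(u;[0,\infty)).
\end{equation}
For $0\le a<1/2$ let $|f|_a=\|(1+\xi)^af\|$. Since
\[
\int_{\eta\in G,\ \eta<\nu}(1+\nu-\eta)^{2a}(1+\eta)^{-2a}d\mu(\eta)\le C_a(1+\nu),
\]
the same computation gives
\begin{equation}\label{weight}
|\Gamma_uf|_a\le C_a\|u\|_{1/2}|f|_a .
\end{equation}

If $u\in H^s$ with $s>1/2$, then $T_u$ is bounded and self-adjoint, and
\begin{equation}\label{product}
\Gamma_{u^2}=T_u\Gamma_u+\Gamma_uT_u .
\end{equation}
Indeed, $\widehat{u^2}(\xi+\eta)=\int_{G\cup(-G)}\widehat u(\xi-\nu)\widehat u(\nu+\eta)\,d\mu(\nu)$. The part $\nu\in G$ gives the first term. The part $\nu\in-G$ gives the second, because $u$ is real. At positive frequencies \eqref{eq} reads $\partial_t\widehat u=-i\widehat F+i\widehat R$. Hence, along a solution,
\begin{equation}\label{lax}
\partial_t\Gamma=-i(A\Gamma+\Gamma A)+i\Gamma_R,\qquad A=\tfrac12(1+T_u).
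\end{equation}

\subsection{The leading eigenfunction}

Let $\sigma=\sigma(u)=\sigma_1$. When $\sigma>0$, define $d=d(u)\ge0$ by
\[
\sigma^2d^2=E(u)-4\pi\sigma^2=\|u\|_0^2+4\pi\sum_{j\ge2}\sigma_j^2 .
\]
In the rest of this section we fix $0<\gamma\le1/8$. Implicit constants depend only on $\gamma$. We work in the open set
\[
\mathcal U=\{u\in H^{1/2}(\X):\ \sigma(u)>1,\ d(u)<d_0\},
\]
where $d_0=d_0(\gamma)\le1/2$ is small enough. On $\mathcal U$,
\begin{equation}\label{basic}
\|u\|_0\le\sigma d,\qquad\sigma_2\le\sigma d,\qquad\|u\|_{1/2}\le4\sigma .
\end{equation}
In particular $\sigma^2$ is a simple eigenvalue of $\Gamma^2$, and there is a unit vector $\psi$, unique up to sign, with
\[
\Gamma\psi=\sigma\psi .
\]
The complex orthogonal complement $\psi^\perp$ is invariant under $\Gamma$, whose norm on it is $\sigma_2$.

Let $y(\xi)=\widehat u(\xi+o)$, so that $\Gamma f(o)=\la y,f\ra$. The function $\psi=\Gamma\psi/\sigma$ is continuous on $G$, and we set
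\[
q=\psi(o)=\la y,\psi\ra/\sigma,\qquad\text{so that}\quad |q|\le d .
\]
On the circle let $S$ be the shift, $Sf(\xi)=f(\xi-1)$ for $\xi>o$ and $Sf(o)=0$. Its adjoint is $S^*f(\xi)=f(\xi+1)$. Define
\[
z=y,\ \ \zeta=1\quad(\X=\R),\qquad z=Sy,\ \ \zeta=\la S^*\psi,\psi\ra\quad(\X=\T),
\]
and, in both cases,
\[
p=\la z,\psi\ra,\qquad Z=Z(u)=\bar\zeta q^2 .
\]
The number $Z$ does not depend on the sign of $\psi$, and it is continuous on $\mathcal U$. The next lemma shows that $\psi$ lives at frequencies of size about $|Z|^{-1}$.

\begin{lemma}\label{eigen}
For $u\in\mathcal U$, $\xi\in G$ and $M\ge1$,
\begin{gather}
|\psi(\xi)|\lesssim|q|(1+\xi)^\gamma,\label{point}\\
\|\one_{\xi>M}\psi\|^2\lesssim|q|^{-1}M^{-(1/2-\gamma)},\label{tail}\\
0\le1-|\zeta|^2\lesssim d^2,\qquad|p-\bar\zeta\sigma q|\lesssim\sigma d^2|q| .\label{zeta}
\end{gather}
In particular $Z\neq0$ and $|Z|\sim|q|^2$.
\end{lemma}

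\begin{proof}
On the line we may assume that $u$ is a Schwartz function, because $\sigma$, $d$ and $\pm\psi$ depend continuously on $u\in H^{1/2}$ (the last one both in $L^2$ and uniformly). Then $\psi$ is smooth and rapidly decreasing. Let $L\psi=\psi'$ if $\X=\R$, and $L\psi=S^*\psi$ if $\X=\T$.

\emph{Step 1.} We claim that
\begin{equation}\label{comm}
(\sigma^2-\Gamma^2)L\psi=Y:=\frac1{2\pi}\big(q\,\Gamma z-\bar p\,y\big).
\end{equation}
On the line, differentiate $\sigma\psi=\Gamma\psi$ in $\xi$ and integrate by parts in $\eta$. This gives $(\sigma+\Gamma)\psi'=-\bar q\,y/2\pi$. Applying $\sigma-\Gamma$ and using $p=\sigma q$ we get \eqref{comm}. On the circle, a shift of the summation index gives
\[
\Gamma S=S^*\Gamma,\qquad \Gamma S^*\psi=\sigma S\psi-\frac{\bar q}{2\pi}z+p\,\one_{\{o\}} .
\]
Applying $\Gamma$ to the second identity and using $\Gamma\one_{\{o\}}=y/2\pi$ we get \eqref{comm} again.

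\emph{Step 2.} Write $L\psi=\ell\psi+g$ with $\ell\in\mathbb C$ and $g\in\psi^\perp$. By \eqref{comm}, $Y\in\psi^\perp$ and
\begin{equation}\label{series}
g=\sigma^{-2}\sum_{n\ge0}(\Gamma/\sigma)^{2n}Y .
\end{equation}
Put $a=\frac12-\gamma$ and $a'=\frac12-\frac\gamma2$. By \eqref{weight} and \eqref{basic},
\[
\|Y\|\lesssim\sigma d\,(\sigma|q|+|p|),\qquad|Y|_{a'}\lesssim\sigma(\sigma|q|+|p|).
\]
Hence $\|g\|\lesssim d(|q|+|p|/\sigma)$. On the circle $\ell=\zeta$ and
\[
p=\la y,S^*\psi\ra=\bar\zeta\sigma q+\la y,g\ra,\qquad|\la y,g\ra|\lesssim d^2(\sigma|q|+|p|).
\]
For small $d_0$ this gives $|p|\le2\sigma|q|$ and the second estimate in \eqref{zeta}. Both are trivial on the line. Thus $\|g\|\lesssim d|q|$ in both cases. On the circle we also have
\begin{equation}\label{modzeta}
1-|\zeta|^2=\frac{|q|^2}{2\pi}+\|g\|^2,
\end{equation}
because $\|S^*\psi\|^2=1-|q|^2/2\pi$. This completes the proof of \eqref{zeta}.

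Next, $Y_n=(\Gamma/\sigma)^{2n}Y$ satisfies $\|Y_n\|\le d^{2n}\|Y\|$ and, by \eqref{weight}, $|Y_n|_{a'}\le C^{2n}|Y|_{a'}$. H\"older's inequality gives
\[
|Y_n|_a\le\big(d^{\,1-a/a'}C^{a/a'}\big)^{2n}|Y|_{a'} .
\]
For small $d_0$ the bracket is at most $1/2$, and \eqref{series} yields
\begin{equation}\label{ga}
|g|_a\lesssim|q| .
\end{equation}

\emph{Step 3.} On the line $\psi'=\ell\psi+g$, with $\re \ell=\re\la\psi',\psi\ra=-|q|^2/4\pi\le0$. On the circle $\psi(\xi+1)=\zeta\psi(\xi)+g(\xi)$, with $|\zeta|\le1$. In both cases
\[
|\psi(\xi)|\le|q|+2\pi\int_{\eta<\xi}|g|\,d\mu\lesssim|q|+|g|_a(1+\xi)^{1/2-a},
\]
which proves \eqref{point}. As $\psi\ne0$, it follows that $q\neq0$.

Finally, for $N\in G$,
\[
|q|^2\|\one_{\xi\ge N}\psi\|^2\lesssim|\psi(N)|^2+\|\one_{\xi\ge N}\,g\| .
\]
On the line this follows by integrating $(|\psi|^2)'=-\frac{|q|^2}{2\pi}|\psi|^2+2\re(g\bar\psi)$ over $[N,\infty)$. On the circle it follows by summing $|\psi(\xi+1)|^2=|\zeta\psi(\xi)+g(\xi)|^2$ over $\xi\ge N$ and using \eqref{modzeta}. For $M\le4$ the bound \eqref{tail} is trivial. For $M>4$ choose $N\in G\cap[M/2,M]$ with $|\psi(N)|^2\lesssim1/M$. By \eqref{ga} we obtain $\|\one_{\xi>M}\psi\|^2\lesssim X^2+X$ with $X=|q|^{-1}M^{-a}$. The left side is at most $1$, so \eqref{tail} follows.
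\end{proof}

\subsection{An equation for $Z$}

\begin{proposition}\label{ode}
Let $u$ be a solution of \eqref{rBO} in $H^s$, $s>1/2$. On any time interval on which $u(t)\in\mathcal U$, the functions $\sigma$ and $Z$ are $C^1$ and
\begin{equation}\label{Zeq}
\big|\dot Z+i(Z+\sigma|Z|)\big|\lesssim\sigma d^{1/2}|Z|,\qquad|\dot\sigma|\lesssim\sigma^2|Z|^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We first estimate the term $\Gamma_R$ in \eqref{lax}. The product law $H^{3/8}\cdot H^{3/8}\subset H^{1/4}$, interpolation, \eqref{basic} and $\sigma>1$ give
\[
\|R\|_{5/4}=\|F\|_{1/4}\lesssim\|u\|_{1/4}+\|u\|_{3/8}^2\lesssim\sigma^2d^{1/2}.
\]
By \eqref{point}, $\int|\psi|^2(1+\eta)^{-3/2}d\mu\lesssim|q|^2$. So by the Cauchy-Schwarz inequality,
\[
|\Gamma_R\psi(\xi)|^2\lesssim|q|^2\int_G|\widehat R(\xi+\eta)|^2(1+\eta)^{3/2}d\mu(\eta).
\]
Taking $\xi=o$, and also integrating in $\xi$, we find
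\begin{equation}\label{force}
|\Gamma_R\psi(o)|+\|\Gamma_R\psi\|\lesssim|q|\,\|R\|_{5/4}\lesssim\sigma^2d^{1/2}|q| .
\end{equation}

The number $\sigma$ is a simple isolated eigenvalue of the $C^1$ family of real symmetric operators $\Gamma$. Hence $\sigma$ and a suitable choice of $\psi$ are $C^1$ in time. Put
\[
\chi=\dot\psi+iA\psi .
\]
Then $\re\la\chi,\psi\ra=0$. Differentiate $\Gamma\psi=\sigma\psi$ and use \eqref{lax}. Since $\Gamma(-iA\psi)=i\Gamma A\psi$, all the terms containing $A$ cancel, and
\begin{equation}\label{chi}
(\sigma-\Gamma)\chi=i\Gamma_R\psi-\dot\sigma\psi .
\end{equation}
The real symmetric operator $\sigma-\Gamma$ vanishes on $\psi$, equals $2\sigma$ on $i\psi$, and is at least $\sigma/2$ on $\psi^\perp$. Therefore
\begin{equation}\label{chibound}
|\dot\sigma|+\sigma\|\chi\|\lesssim\|\Gamma_R\psi\|\lesssim\sigma^2d^{1/2}|q| ,
\end{equation}
which gives the second estimate in \eqref{Zeq}.

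We may evaluate at the point $o$. Indeed, $\psi=\Gamma\psi/\sigma$ is $C^1$ in time with values in the bounded continuous functions on $G$, and $T_u\psi$ is continuous. From \eqref{chi},
\[
\sigma\chi(o)=\la y,\chi\ra+i\Gamma_R\psi(o)-\dot\sigma q,
\]
so that $|\chi(o)|\lesssim\sigma d^{1/2}|q|$ by \eqref{force} and \eqref{chibound}. Since $u$ is real,
\[
T_u\psi(o)=mq+\bar p,
\]
where $m=0$ on the line and $m$ is the mean of $u$ on the circle. In particular $|m|\le\sigma d$. With \eqref{zeta} we obtain
\begin{equation}\label{qeq}
\dot q=-iA\psi(o)+\chi(o)=-\frac i2\big(q+\sigma\zeta\bar q\big)+O(\sigma d^{1/2}|q|).
\end{equation}

On the circle $(S^*T_u-T_uS^*)\psi=qy/2\pi$, and so
\[
\dot\zeta=-\frac i2\la(S^*T_u-T_uS^*)\psi,\psi\ra+O(\|\chi\|)=O(\sigma|q|^2+\|\chi\|)=O(\sigma d^{1/2}).
\]
On the line $\dot\zeta=0$. In both cases \eqref{qeq} gives
\[
\dot Z=-i\big(Z+\sigma|\zeta|\,|Z|\big)+O(\sigma d^{1/2}|q|^2),
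\]
and we conclude by \eqref{zeta}.
\end{proof}

\section{Proof of Theorem \ref{Main1}}

We use Section 2 with $\gamma=\eps/16$. Implicit constants now depend only on $\beta_0$ and $\eps$. Put $\kappa_0=\sqrt{1-\beta_0^{-2}}$, so that $\kappa\ge\kappa_0\beta$.

\emph{Step 1: a repelling sector.} Write $Z=|Z|e^{i\omega}$. By Proposition \ref{ode},
\begin{equation}\label{polar}
\dot\omega=-(1+\sigma\cos\omega)+O(\sigma d^{1/2}),\qquad
\frac d{dt}\log|Z|=-\sigma\sin\omega+O(\sigma d^{1/2}).
\end{equation}
Let $\omega_*\in(\pi/2,\pi)$ be given by $\cos\omega_*=-1/\beta$. Then $\beta\sin\omega_*=\kappa$. Put $h=\eps\kappa_0/8$ and $I=[\omega_*-h,\omega_*+h]$. On $I$ we have $\sin\omega\ge\kappa_0/2$ and $|\beta\sin\omega-\kappa|\le\eps\kappa/8$. Consequently
\[
\mp\big(1+\beta\cos(\omega_*\pm h)\big)\ge\beta h\kappa_0/2 .
\]
Consider the open set
\[
\mathcal V=\{u\in H^{1/2}:\ |\sigma(u)-\beta|<\beta d_1,\ d(u)<d_1\}.
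\]
We fix $d_1=d_1(\beta_0,\eps)>0$ so small that $\mathcal V\subset\mathcal U$, that $(1-d_1)^2>1-\eps$, and that \eqref{polar} implies the following whenever $u(t)\in\mathcal V$:
\begin{gather}
\pm\dot\omega>0\qquad\text{if }\omega=\omega_*\pm h,\label{exit}\\
\Big|\frac d{dt}\log|Z|+\kappa\Big|\le\frac\eps4\kappa\qquad\text{if }\omega\in I .\label{rate}
\end{gather}

\emph{Step 2: the initial data.} The Hankel operator of $U_{\beta,\lambda,\theta}$ has rank one. As $\|e^{-\lambda\xi}\|^2=1/a_\lambda$, we have $\sigma=\beta$ and $\psi=a_\lambda^{1/2}e^{i\theta/2}e^{-\lambda\xi}$. So $Z(U_{\beta,\lambda,\theta})$ is a positive multiple of $e^{i\theta}$. By \eqref{Unorm} and \eqref{HS}, the functions $U_{\beta,\lambda,\theta}+\tau b_\theta$, $0\le\tau\le1$, satisfy
\begin{equation}\label{init}
\sigma=\beta(1+O(c)),\qquad E=4\pi\beta^2(1+O(c)),\qquad|Z|\le d^2\lesssim c .
\end{equation}
For small $c$ they all belong to $\mathcal V$, where $Z$ does not vanish. By homotopy in $\tau$, the loop $\theta\mapsto Z(U_{\beta,\lambda,\theta}+b_\theta)$ has winding number one. Hence it has a continuous argument $\omega_0(\theta)$, $\theta\in\R$, which takes every real value, and there are $\theta_-<\theta_+$ with
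\[
\omega_0(\theta_\pm)=\omega_*\pm h,\qquad\omega_0([\theta_-,\theta_+])=I .
\]

\emph{Step 3: shooting.} Let $\theta\in[\theta_-,\theta_+]$. Let $u$ be the solution with datum $U_{\beta,\lambda,\theta}+b_\theta$, and let $\omega(t)$ be the continuous argument of $Z(u(t))$ with $\omega(0)=\omega_0(\theta)$. As long as $u(t)\in\mathcal V$ and $\omega(t)\in I$, estimates \eqref{Zeq}, \eqref{rate} and \eqref{init} give
\[
|\sigma(t)-\sigma(0)|\lesssim\beta^2|Z(0)|^{1/2}\int_0^\infty e^{-\kappa t'/4}dt'\lesssim\beta c^{1/2}.
\]
By conservation of energy, $d(t)^2=E/\sigma(t)^2-4\pi\lesssim c^{1/2}$. We fix $c$ so small that these bounds imply $|\sigma(t)-\beta|\le\beta d_1/2$ and $d(t)\le d_1/2$. Then $u(t)$ stays in $\mathcal V$ up to and including the first time $T(\theta)\in[0,\infty]$ at which $\omega$ meets $\partial I$.

Let $\Theta_\pm$ be the set of $\theta\in[\theta_-,\theta_+]$ with $T(\theta)<\infty$ and $\omega(T(\theta))=\omega_*\pm h$. These sets are disjoint and $\theta_\pm\in\Theta_\pm$. They are relatively open, by \eqref{exit} and continuous dependence on the data. Since an interval is connected, there is $\theta$ with $T(\theta)=\infty$. For this $\theta$ we have $u(t)\in\mathcal V$ and
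\begin{equation}\label{Zdecay}
|Z(0)|e^{-(1+\eps/4)\kappa t}\le|Z(t)|\le|Z(0)|e^{-(1-\eps/4)\kappa t}\qquad\text{for all }t\ge0 .
\end{equation}

\emph{Step 4: location of the energy.} Let $N_\pm=e^{(1\pm\eps)\kappa t}$. By Lemma \ref{eigen},
\[
\|\one_{\xi<N_-}\psi\|^2\lesssim|Z|N_-^{1+2\gamma},\qquad
\|\one_{\xi>N_+/2}\,\psi\|^2\lesssim\big(|Z|N_+^{1-2\gamma}\big)^{-1/2}.
\]
Both quantities tend to zero as $t\to\infty$, by \eqref{Zdecay} and the inequalities
\[
(1-\eps)(1+2\gamma)<1-\eps/4,\qquad(1+\eps)(1-2\gamma)>1+\eps/4 .
\]
Thus $\psi_1=\one_{[N_-,N_+/2]}\psi$ satisfies $\|\psi-\psi_1\|\to0$, and
\[
\sigma=\la\Gamma_u\psi,\psi\ra=\la\Gamma_u\psi_1,\psi_1\ra+o(1).
\]
The last scalar product only involves $\widehat u$ on $[N_-,N_+]$. Applying \eqref{HS} to the corresponding frequency truncation of $u$, we get
\[
4\pi\sigma(t)^2\le\mathcal E(u(t);[N_-,N_+])+o(1).
\]
Since $\sigma(t)^2\ge(1-d_1)^2\beta^2$ and $(1-d_1)^2>1-\eps$, this proves \eqref{cascade}.\qed

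\section{Proof of Theorem \ref{Main2}}

(i) Let $w_s(\xi)=\xi(1+|\xi|)^{2s-1}$. The linear part of \eqref{eq} preserves $\|u\|_s$. After symmetrization, the quadratic part gives
\[
\Big|\frac d{dt}\|u\|_s^2\Big|\lesssim\iint_{\substack{\xi_1+\xi_2+\xi_3=0\\|\xi_1|\le|\xi_2|\le|\xi_3|}}
\Big|\sum_{j=1}^3w_s(\xi_j)\Big|\prod_{j=1}^3|\widehat u(\xi_j)|\,d\mu(\xi_2)d\mu(\xi_3).
\]
In this region $|\xi_3|\le2|\xi_2|$. As $w_s$ is odd, the mean value theorem gives
\[
\Big|\sum_j w_s(\xi_j)\Big|\le C_s|\xi_1|(1+|\xi_3|)^{2s-1}.
\]
So the integral is at most $C_s\iint K(\xi_2,\xi_3)f(\xi_2)f(\xi_3)\,d\mu\,d\mu$, where
\[
f=(1+|\xi|)^s|\widehat u|,\qquad K=\frac{|\xi_1|\,|\widehat u(\xi_1)|}{1+|\xi_3|}\,\one_{|\xi_1|\le|\xi_2|\le|\xi_3|}.
\]
By the Cauchy-Schwarz inequality, $\int_{|\xi_1|\le N}|\xi_1||\widehat u|\,d\mu\lesssim(1+N)E^{1/2}$. Hence the integral of $K$ in either variable is $O(E^{1/2})$. Schur's test gives $|\frac d{dt}\|u\|_s^2|\le C_sE^{1/2}\|u\|_s^2$, and (i) follows.

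(ii) Let $\beta=\beta_0=\sqrt{E_0/4\pi}>1$. Choose $\eps\le1/2$ with $(1-\eps)\sqrt{\beta^2-1}\ge k$. On the line fix $\phi\in C_c^\infty(\R)$ equal to $1$ near $0$, and on the circle let $\phi=1$. The explicit formula for the profile gives $\|(1-\phi)U_{\beta,\lambda,\theta}\|_1=O(\lambda)$, uniformly in $\theta$. Let
\[
\varphi_\theta=\rho_\theta\,\phi\,U_{\beta,\lambda,\theta},
\]
with $\rho_\theta>0$ chosen so that $E(\varphi_\theta)=E_0$. By \eqref{Unorm}, $\rho_\theta\to1$ as $\lambda\to0$, and $b_\theta=\varphi_\theta-U_{\beta,\lambda,\theta}$ tends to $0$ in $H^{1/2}$, uniformly in $\theta$. For small $\lambda$, Theorem \ref{Main1} with $s=1$ gives a datum $\varphi_\theta\in C_c^\infty$ for which \eqref{cascade} holds. For large $t$ and every $s>1/2$ it follows that
\[
\|u(t)\|_s^2\ge e^{(2s-1)kt}\,\mathcal E\big(u(t);[e^{kt},\infty)\big)\ge e^{(2s-1)kt}.
\]

(iii) Let $b\in C_c^\infty(\X)$ and $c=c(2,1/2)$. Choose $\beta\ge2$ with $c\beta\ge\|b\|_{1/2}$ and $\sqrt{\beta^2-1}\ge2k$. By Theorem \ref{Main1} with $b_\theta=b$, for every $\lambda\le c$ there is $\theta$ such that the solution with datum $b+U_{\beta,\lambda,\theta}$ satisfies \eqref{growth}. By \eqref{Unorm} and interpolation, $\|U_{\beta,\lambda,\theta}\|_r\to0$ as $\lambda\to0$. Since $C_c^\infty$ is dense in $H^r$, the proof is complete.\qed

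\section{Proof of Theorem \ref{Main3}}

Here $\X=\R$, $1/2<s<1$, and $\Pi$ is the projection onto nonnegative frequencies. We use the following result of Pocovnicu \cite{Po1}, see also \cite[Proposition 1.3]{Po2}. The solution of the cubic Szeg\H o equation
\[
i\partial_\tau W^\flat=\Pi(|W^\flat|^2W^\flat),\qquad W^\flat(0,x)=\frac1{x+i}-\frac2{x+2i},
\]
belongs to $C(\R;\Pi H^s)$, has constant $L^2$ norm, and satisfies $\|W^\flat(\tau)\|_s\ge c_s\tau^{2s-1}$ for large $\tau$. Thus $W(\tau,x)=\ov{W^\flat(\tau/2,-x)}$ satisfies
\begin{equation}\label{szego}
\partial_\tau W=\tfrac i2\Pi(|W|^2W),\qquad\|D^sW(\tau)\|_0\to\infty\quad(\tau\to+\infty).
\end{equation}

\begin{lemma}\label{inflation}
For all $\delta_0,M>0$ there are a solution $v$ of \eqref{rBO} and $T>0$ with $\|v(0)\|_s<\delta_0$ and $\|v(T)\|_s>M$.
\end{lemma}

\begin{proof}
Fix $\delta,\tau_0>0$, put $\beta=\delta\lambda^{s-1/2}$, and let $\lambda\to0$. Since $1/2<s<1$,
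\begin{equation}\label{scales}
\beta\to0,\qquad\lambda^{1/2}=o(\beta),\qquad\lambda\log(1/\lambda)=o(\beta^2).
\end{equation}
Let $v$ be the solution with $v(0,x)=2\beta\re W(0,x/\lambda)$. Then $\|v(0)\|_s\le C\delta$, with $C$ independent of $\lambda$, $\delta$ and $\tau_0$. Define $V$ by $\Pi v(t,x)=\beta e^{-it}V(t,x/\lambda)$. Then $V(0)=W(0)$, and \eqref{eq} becomes
\[
\partial_tV=iK_\lambda V+\beta(1-K_\lambda)\mathcal Q(t,V),\qquad
\mathcal Q(t,V)=-i\big(\tfrac12e^{-it}V^2+e^{it}\Pi|V|^2\big),
\]
where $K_\lambda$ has symbol $\lambda/(\lambda+|\xi|)$.

We work in the Wiener algebra, with norm $\|f\|_{\mathcal A}=\int|\widehat f|\,d\mu$. On it $\Pi$ is bounded, $e^{itK_\lambda}$ is an isometry, and
\begin{equation}\label{K}
\|K_\lambda f\|_{\mathcal A}\lesssim\lambda^{1/2}\|f\|_0,\qquad
\|K_\lambda f\|_{\mathcal A}\lesssim\lambda\log(1/\lambda)\|\widehat f\|_{L^\infty}+\lambda\|f\|_{\mathcal A}.
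\end{equation}
On $[0,\tau_0]$ the function $W$ is bounded in $\mathcal A\cap L^2$. Moreover $\widehat W$ is bounded in $L^\infty$, since this holds at $\tau=0$ and $\partial_\tau W$ is the projection of a function which is bounded in $L^1$.

Let $T=\tau_0/\beta^2$ and $B=1+\sup_{[0,\tau_0]}\|W\|_{\mathcal A}$. Consider an interval $[0,T']\subset[0,T]$ on which $\|V\|_{\mathcal A}\le B$. Error terms below are measured in $\mathcal A$, uniformly on this interval. For small $\lambda$ we have $|v|\le1$ there, so $P(v)\sim\|v\|_0^2$, and the conservation of $P$ gives $\|V\|_0\lesssim1$. Let
\[
\mathcal P(t,V)=\tfrac12e^{-it}V^2-e^{it}\Pi|V|^2,\qquad\widetilde V=V-\beta\mathcal P(t,V).
\]
The partial derivative of $\mathcal P$ in $t$ is $\mathcal Q$. By \eqref{K}, the terms $K_\lambda V$, $K_\lambda\mathcal P$ and $K_\lambda\mathcal Q$ are $O(\lambda^{1/2})$. With $\mathcal C(t,V)=-d_V\mathcal P(t,V)[\mathcal Q(t,V)]$ we obtain
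\begin{equation}\label{normal}
\begin{aligned}
\partial_t\widetilde V&=iK_\lambda\widetilde V+\beta^2\mathcal C(t,V)+O(\beta\lambda^{1/2})\\
&=iK_\lambda\widetilde V+\beta^2\mathcal C(t,\widetilde V)+o(\beta^2).
\end{aligned}
\end{equation}
Here $\mathcal C$ is a trigonometric polynomial in $t$, whose coefficients are bounded cubic maps on $\mathcal A$ and on $\mathcal A\cap L^2$. Its mean in $t$ is
\[
\mathcal C_0(V)=iV\,\Pi|V|^2-\tfrac i2\Pi(|V|^2V)+i\Pi\big(V\,\ov{\Pi|V|^2}\big)=\tfrac i2\Pi(|V|^2V).
\]
Let $\mathcal D(t,V)=\int_0^t(\mathcal C(t',V)-\mathcal C_0(V))\,dt'$, which is periodic in $t$, and put
\[
V^\sharp(t)=W(\beta^2t)+\beta^2\mathcal D(t,W(\beta^2t)).
\]
By \eqref{szego}, $\partial_tV^\sharp=\beta^2\mathcal C(t,V^\sharp)+O(\beta^4)$. By \eqref{K} and \eqref{scales},
\[
K_\lambda V^\sharp=O\big(\lambda\log(1/\lambda)+\beta^2\lambda^{1/2}\big)=o(\beta^2).
\]
So $V^\sharp$ also satisfies \eqref{normal}, and $V^\sharp(0)-\widetilde V(0)=O(\beta)$. Duhamel's formula and Gronwall's inequality give $\|\widetilde V-V^\sharp\|_{\mathcal A}=o(1)$, and hence $\|V(t)-W(\beta^2t)\|_{\mathcal A}=o(1)$, on $[0,T']$. By continuity we may therefore take $T'=T$ when $\lambda$ is small.

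Thus $V(T)\to W(\tau_0)$ in $\mathcal A$. Since $\|v(T)\|_s\ge\delta\|D^sV(T)\|_0$, Fatou's lemma gives
\[
\liminf_{\lambda\to0}\|v(T)\|_s\ge\delta\|D^sW(\tau_0)\|_0 .
\]
It remains to choose $\delta<\delta_0/C$, then $\tau_0$ large, and then $\lambda$ small.
\end{proof}

For $M\in\mathbb N$, let $\mathcal O_M$ be the set of $\varphi\in H^s(\R)$ such that $\|u(t)\|_s>M$ for some $t\ge0$. This set is open. To see that it is dense, let $u$ be any solution, with datum $\varphi$, and let $v$ and $T$ be given by Lemma \ref{inflation}. Put $v_n(t,x)=v(t,x-n)$. Then $u+v_n$ solves \eqref{eq} up to the error $\partial_x(1+D)^{-1}(uv_n)$. This error tends to $0$ in $C([0,T];H^s)$ as $n\to\infty$, because $u([0,T])$ and $v([0,T])$ are compact in the algebra $H^s$, in which $C_c^\infty$ is dense. By Gronwall's inequality, the solution $u_n$ with datum $\varphi+v_n(0)$ satisfies
\[
\|u_n(T)-u(T)-v_n(T)\|_s\to0 .
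\]
Since $v_n(T)$ tends weakly to $0$,
\[
\|u_n(T)\|_s^2\to\|u(T)\|_s^2+\|v(T)\|_s^2>M^2 .
\]
So $\mathcal O_M$ contains a point at distance less than $\delta_0$ from $\varphi$, and it is dense.

By Baire's theorem $\bigcap_M\mathcal O_M$ is a dense $G_\delta$ set, and on it $\limsup_{t\to+\infty}\|u(t)\|_s=\infty$. The symmetry $u(t,x)\mapsto u(-t,-x)$ of \eqref{rBO} gives a dense $G_\delta$ set for negative times. The intersection of the two sets has the required properties.\qed

\end{document}
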